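\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bo}{\partial M}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Sharp stability for $C^2$ metrics]{Sharp stability in tensor tomography for $C^2$ metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
Consider a compact Riemannian manifold $(M,g)$ with boundary, of dimension $n\ge2$. For a symmetric $m$-tensor field $f$, write $f(x,v)=f_{i_1\dots i_m}(x)v^{i_1}\cdots v^{i_m}$. The geodesic ray transform assigns to each unit speed geodesic $\gamma$ joining two boundary points the number
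\be{01}
If(\gamma)=\int f(\gamma(t),\dot\gamma(t))\,\d t .
\ee
It annihilates the \textit{potential fields} $dw$, where $d$ is the symmetrized covariant derivative and $w\in H^1_0(M)$ is a symmetric $(m-1)$-tensor field. We call $I$ \textit{s-injective} if its kernel in $L^2(M)$ contains nothing else. For smooth simple metrics this is known when $m\le1$ \cite{Mu77,AnikonovR}, when $n=2$ \cite{PSU-surfaces}, under curvature bounds \cite{Sh-book}, and generically \cite{SU-JAMS,CL}.

Stefanov \cite{S} showed that for $m=2$, s-injectivity implies a stability estimate with no loss of derivatives. His theorem requires a simple metric of class $C^k$ with $k$ large, at least $2n+1$, because the proof uses a pseudodifferential parametrix. The transform itself needs far less. Geodesics are determined by their initial data when $g\in C^{1,1}$, although this can fail in each $C^{1,\alpha}$ with $\alpha<1$ \cite{Hartman}. Still, even injectivity on scalar $L^2$ functions has been known only for simple metrics of class $C^{5,\alpha}$ \cite{KMS}.

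In this paper we prove the sharp estimate for $C^2$ metrics, in every dimension and for every $m$, with a constant that is uniform under small $C^{1,1}$ perturbations. We also prove s-injectivity for all simple $C^2$ metrics when $m\le1$ or $n=2$, so in those cases the estimate is unconditional.

\section{Main Results}
\begin{definition}
Let $M$ be diffeomorphic to a closed ball. A metric $g\in C^2(M)$ is called simple if
\begin{enumerate}
\item[(a)] the second fundamental form of $\bo$ is positive definite;
\item[(b)] all maximal geodesics have finite length and are free of conjugate points.
\end{enumerate}
\end{definition}

The definition in \cite{S}, through the exponential map, implies this one. For smooth metrics the two are equivalent \cite[Section~3.8]{PSU-book}.

We identify $M$ with $\{|x|\le1\}\subset\R^n$ and extend $g$ to a $C^2$ metric on $\R^n$. Here $|\cdot|$ is the Euclidean norm, and $|\cdot|_g$ will be the Riemannian one. Simplicity persists if the ball is slightly enlarged or $g$ is slightly changed in $C^2$. Indeed, (a) is an open condition, and exit times stay bounded by compactness. Since the curvature stays bounded, a sequence of conjugate pairs would then accumulate at a conjugate pair of $(M,g)$. Fix $1<r_1<r_2<r_3$ such that all the balls $\{|x|\le r\}$, $1\le r\le r_3$, are simple, and put
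\[
M_1=\{|x|\le r_1\},\qquad B=\{|x|<r_2\}.
\]
Tensor fields on $M$ are extended by zero.

The potential fields form a closed subspace of $L^2(M)$. The orthogonal projection of $f$ onto its complement is the \textit{solenoidal part} $f^s$, with $f^s=f$ if $m=0$. We view $If$ as a function on the set $\partial_-SM_1$ of inward unit vectors $(x,\omega)$ over $\bo_1$. It vanishes near the tangential directions. Sobolev norms on $\partial_-SM_1$ are taken in the variables $(x,\omega/|\omega|)$, whose range does not depend on $g$. By Santal\'o's formula, the normal operator $N=I^*I$, for the usual measure $|\langle\nu,\omega\rangle|\,\d\sigma$ on $\partial_-SM_1$, is
\be{N}
(Nf)^{i_1\dots i_m}(x)=\int_{|\omega|_g=1}\omega^{i_1}\cdots\omega^{i_m}\,If(\gamma_{x,\omega})\,\d\sigma_x(\omega),
\ee
where $\gamma_{x,\omega}$ is the maximal geodesic through $(x,\omega)$.

Two sharp estimates are known for sufficiently smooth, simple, s-injective metrics. The first is
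\be{est1}
\|f^s\|_{L^2(M)}/C\le\|Nf\|_{H^1(M_1)}\le C\|f^s\|_{L^2(M)} .
\ee
It is due to Stefanov and Uhlmann \cite{SU-Duke} for $m\le1$ and to Stefanov \cite{S} for $m=2$. In \cite{S}, $C$ is also shown to be uniform under small $C^3$ perturbations of the $C^k$ metric. The second is
\be{est2}
\|f^s\|_{L^2(M)}/C\le\|If\|_{H^{1/2}(\partial_-SM_1)}\le C\|f^s\|_{L^2(M)} .
\ee
Assylbekov and Stefanov \cite{AS} derived it from \eqref{est1} for smooth metrics and $m\le2$. Versions for all $m$, with other $H^{1/2}$ norms, were proved for the Euclidean metric in \cite{BS} and for smooth metrics of non-positive curvature in \cite{PS}.

Work on rough metrics has focused on uniqueness. Ilmavirta and Kykk\"anen proved s-injectivity for simple $C^{1,1}$ metrics when $m\le1$ \cite{IK1}, and for all $m$ in non-positive curvature \cite{IK2}, but for fields that are at least Lipschitz. Injectivity on scalar $L^2$ functions was obtained for $g\in C^{n+8}$ by Ilmavirta, Kykk\"anen and Lam \cite{IKL}. Kirkkopelto, Manu and Salo \cite{KMS} lowered this to $g\in C^{5,\alpha}$ and allowed $f\in L^p$, $p>1$.

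\begin{theorem}\label{thm_1}
Let $m\ge0$, and let $g_0\in C^2(M)$ be a simple metric whose ray transform is s-injective.

(a) Estimates \eqref{est1} and \eqref{est2} hold for $g=g_0$ and all $f\in L^2(M)$.

(b) There is $\eps>0$ such that they hold, with one constant $C$, for all metrics $g\in C^{1,1}(M_1)$ with $\|g-g_0\|_{C^{1,1}(M_1)}<\eps$.
\end{theorem}

Without s-injectivity, the solenoidal kernel is finite dimensional; see Proposition~\ref{pr_3}. In the following cases the hypothesis can be dropped.

\begin{theorem}\label{thm_2}
Let $g\in C^2(M)$ be simple. If $m\le1$, or if $n=2$ and $m$ is arbitrary, then $I$ is s-injective. Hence \eqref{est1} and \eqref{est2} hold.
\end{theorem}

Whether the s-injective simple metrics form an open set in $C^3$ is left undecided in \cite{S}. They do, already in $C^2$.

\begin{corollary}\label{cor_1}
For each $m$, the set of all simple $C^2$ metrics with an s-injective ray transform is open in $C^2(M)$. For $m=2$ it is dense among the simple metrics.
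\end{corollary}

We do not treat all simple $C^{1,1}$ metrics: continuity of the second derivatives of $g_0$ is needed to apply Lemma~\ref{l_cone}. Nor do we settle s-injectivity for $n\ge3$, $m\ge2$.

For $g\in C^2$ the Schwartz kernel of $N$ is in general only continuous off the diagonal, and we do not use it. We work with the transport equation and prove a G\aa rding inequality for $N$. The main tool is a velocity averaging lemma in the sense of \cite{GLPS}, with the full gain of half a derivative under a Lipschitz force. Its proof combines the multiplier method of Ars\'enio and Lerner \cite{AL} and Jabin, Lin and Tadmor \cite{JLT} with Calder\'on's commutator estimate. For $L^1$ compactness under a Lipschitz force, see \cite{HK}. The use of Korn's inequality in $M_1\setminus M$ is taken from \cite{S}, and the passage from \eqref{est1} to \eqref{est2} follows the plan of \cite{AS}.

\section{Proofs}
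\subsection{Proof of Theorem~\ref{thm_1}(a)}\label{s_1}
Let $g_0$ be a simple $C^2$ metric, not yet assumed s-injective. Up to Section~\ref{s_5}, $g$ ranges over a small $C^{1,1}$ neighborhood of $g_0$, which we may shrink, and \textit{all constants are uniform in $g$}. We extend $g-g_0$ to $\R^n$ by a bounded extension operator. We write $\|\cdot\|_s$ for the norm of $H^s(\R^n)$, $\|\cdot\|$ for norms and operator norms in $L^2(\R^{2n})$, and $(\cdot,\cdot)$ for Euclidean $L^2$ pairings. Let $\Lambda=(1-\Delta_x)^{1/2}$. The Euclidean symmetrized derivative and divergence are $d_e$ and $\delta_e=-d_e^*$. Terms involving $d$, $d_e$ or $\delta_e$ are absent when $m=0$.

We first express $N$ through a flow on $\R^{2n}$. Choose $0\le\kappa\in C_0^\infty(0,\infty)$ with $\int\kappa^2r^{n+2m-2}\,\d r=1$, such that $\kappa(|v|_g)$ is a positive constant $\kappa_*$ for $x\in\bar B$, $1\le|v|\le2$. Choose $R_0$ with $\kappa(|v|_g)=0$ for $x\in\bar B$, $|v|\ge R_0$. With $\Gamma$ the Christoffel symbols of $g$, set
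\[
X=v\cdot\nabla_x+Y,\qquad Y=-\beta_0(x,v)\,\Gamma_x(v,v)\cdot\nabla_v .
\]
Here $\beta_0\in C_0^\infty(\{|x|<r_3\}\times\R^n)$, $0\le\beta_0\le1$, and $\beta_0=1$ near the lifts of all geodesic segments in $\bar B$ whose initial velocity satisfies $|v|\le2R_0$. The flow $\varphi_t$ of $X$ is bi-Lipschitz. Strict convexity of the spheres gives
\[
X^2|x|^2/2=|v|^2-\beta_0\,x\cdot\Gamma_x(v,v)>0\quad\text{if }|x|\ge1,\ x\cdot v=0,\ v\ne0 .
\]
So a trajectory that leaves a ball $\{|x|\le r\}$, $r\ge1$, never returns to it.

Put $U_tu=u\circ\varphi_t$, and $U[\sigma]=\int\sigma(t)U_t\,\d t$ for a compactly supported function or measure $\sigma$. A \textit{weight} is a matrix valued function $a(x,v)$, supported in a fixed compact subset of $B\times\{|v|\le R_0\}$, such that each $\partial_v^\alpha a$ is Lipschitz, uniformly in $g$. Set
\[
E_af(x,v)=a(x,v)f(x),\qquad E_a^*u(x)=\int a(x,v)^*u(x,v)\,\d v .
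\]
For a real $\chi\in C_0^\infty(B)$ define weights $b$, $b'$ by
\[
E_bf=\chi(x)\kappa(|v|_g)f(x,v),\qquad b'=(\det g)\,b .
\]
Their first derivatives are weights too. Let $\rho\in C_0^\infty(\R)$ equal $1$ on a sufficiently large interval around $0$. Since exit times from $\bar B$ are uniformly bounded,
\be{Uf}
U[\rho]E_bf(x,r\omega)=\kappa(r)r^{m-1}I(\chi f)(\gamma_{x,\omega}),\qquad x\in\bar B,\ |\omega|_g=1 .
\ee
Polar coordinates and \eqref{N} give
\be{P}
P:=E_{b'}^*U[\rho]E_b=\chi\sqrt{\det g}\,N\chi .
\ee
In particular $(Pf,h)$ is the inner product of $I(\chi f)$ and $I(\chi h)$, so $P$ is symmetric and nonnegative. We complete it to
\be{L}
L=P+(1-\chi)\Lambda^{-1}(1-\chi)+\delta_e^*\Lambda^{-3}\delta_e .
\ee
The next two propositions replace the pseudodifferential calculus. They are proved in Sections~\ref{s_3}--\ref{s_5}.

\begin{proposition}\label{pr_1}
Let $a$ and $\nabla a$ be weights, and let $\sigma$ be compactly supported and of bounded variation. For $|s|\le1/2$, the following maps are bounded:
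\begin{align*}
U[\sigma]E_a&:H^s(\R^n)\to H^{s+1/2}(\R^{2n}),\\
E_a^*U[\sigma]&:H^{s+1/2}(\R^{2n})\to H^{s+1}(\R^n).
\end{align*}
\end{proposition}

\begin{proposition}\label{pr_2}
The operators $P$ and $L$ are bounded from $H^s$ to $H^{s+1}$ for $|s|\le1/2$, and there is $c>0$ with
\be{G1}
(Lf,f)\ge c\|f\|_{-1/2}^2-C\|f\|_{-1}^2,\qquad f\in H^{-1/2}.
\ee
Let $s=0$ or $s=1/2$. If $f\in H^{s-1/2}$ and $Lf\in H^{s+1}$, then $f\in H^s$ and
\be{reg}
\|f\|_s\le C\big(\|Lf\|_{s+1}+\|f\|_{s-1/2}\big).
\ee
\end{proposition}

We begin with the upper bounds. Let $f\in L^2(M)$. Take $\chi=1$ on $M_1$, take $\chi_1\in C_0^\infty(B)$ equal to $1$ near $\supp\chi$, and put $u=\chi_1U[\rho]E_bf$. The map
\[
(x,\omega,r,t)\mapsto\varphi_t(x,r\omega),\qquad (x,\omega)\in\partial_-SM_1,\ r>0,
\]
is injective. By transversality it is locally bi-Lipschitz, with uniform constants on compact sets. In these coordinates $u=\chi_1\kappa(r)r^{m-1}If(x,\omega)$, and $If$ is recovered from $u$ by averaging in $r$ and over small $t$. After a cutoff in $(x,\omega)$ equal to $1$ on the geodesics meeting $M$, both operations are bounded on $L^2$ and $H^1$. By interpolation, $\|u\|_{H^{1/2}}$ and $\|If\|_{H^{1/2}}$ are comparable.

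Since $u$ is flow invariant over a neighborhood of $\supp\chi$, we have $Pf=E_{b'}^*U[\sigma]u$ for a smooth $\sigma$ with integral $1$ and support close to $0$. Proposition~\ref{pr_1} with $s=0$ now gives
\be{up}
\|Nf\|_{H^1(M_1)}\le C\|If\|_{H^{1/2}(\partial_-SM_1)}\le C'\|f\|_{L^2(M)} .
\ee
On the right we may replace $f$ by $f^s$, because $If=If^s$. Thus only the first inequality in \eqref{est1} remains.

\begin{proposition}\label{pr_3}
Whether or not $I$ is s-injective,
\[
\|f^s\|_{L^2(M)}\le C\big(\|Nf\|_{H^1(M_1)}+\|f\|_{-1/2}\big),\qquad f\in L^2(M).
\]
\end{proposition}

\begin{proof}
Now take $\chi_0,\chi\in C_0^\infty(M_1^{\rm int})$ with $\chi_0=1$ near $M$ and $\chi=1$ on $\supp\chi_0$. Put
\be{gauge}
w_0=(\delta_ed_e-1)^{-1}\delta_ef,\qquad w=\chi_0w_0,\qquad \tilde f=f-dw .
\ee
The map $f\mapsto w_0$ is a Fourier multiplier of order $-1$. The map $f\mapsto(1-\chi_0)w_0$ is smoothing, since $\supp f\subset M$. We have
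\[
\delta_e\tilde f=-w_0+\delta_ed_e\big((1-\chi_0)w_0\big)-\delta_e(d-d_e)w ,
\]
and $d-d_e$ is multiplication by a Lipschitz matrix. Hence $\|\delta_e\tilde f\|_s\le C\|f\|_s$ for $s=-1,0$. Since $I\tilde f=If$,
\be{Lf}
L\tilde f=\chi\sqrt{\det g}\,Nf+\delta_e^*\Lambda^{-3}\delta_e\tilde f .
\ee
By \eqref{reg} with $s=0$,
\be{tf}
\|\tilde f\|_0\le C\big(\|Nf\|_{H^1(M_1)}+\|f\|_{-1/2}\big).
\ee
This finishes the proof if $m=0$.

For $m\ge1$ we use Korn's inequality in the following form \cite{Smith}. If a homogeneous first order system $A(D)$ with constant coefficients has an injective symbol at every $\xi\in\mathbb C^n\setminus0$, then on a bounded smooth domain $\Omega$,
\[
\|w\|_{H^1(\Omega)}\le C\big(\|A(D)w\|_{L^2(\Omega)}+\|w\|_{L^2(\Omega)}\big).
\]
This applies to $d_e$, whose symbol multiplies a polynomial in $v$ by $i\xi\cdot v$. In $\Omega=M_1^{\rm int}\setminus M$ we have $dw=-\tilde f$, so $\|w\|_{H^1(\Omega)}\le C(\|\tilde f\|_0+\|f\|_{-1})$. Extend $w|_\Omega$ to $w'\in H^1(M_1)$ obeying a bound of the same form. Then $w-w'\in H^1_0(M)$ and $f=\tilde f+dw'+d(w-w')$. Therefore $\|f^s\|_{L^2(M)}\le\|\tilde f+dw'\|_{L^2(M)}$, and \eqref{tf} gives the claim.
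\end{proof}

Suppose that $g=g_0$ is s-injective and the first inequality in \eqref{est1} fails. Then there are solenoidal $f_k$ with $\|f_k\|_{L^2(M)}=1$ and $Nf_k\to0$ in $H^1(M_1)$. A subsequence converges to some $f$, weakly in $L^2(M)$ and strongly in $H^{-1/2}$. By Proposition~\ref{pr_3}, $f\ne0$. But $f$ is solenoidal and $Nf=0$, hence $If=0$. This contradiction proves (a).

\subsection{Proof of Theorem~\ref{thm_1}(b) and Corollary~\ref{cor_1}}
The constants in \eqref{up} and Proposition~\ref{pr_3} are uniform. So if (b) fails, there are $g_k\to g_0$ in $C^{1,1}$ and $g_k$-solenoidal $f_k$ of norm $1$ with $N_{g_k}f_k\to0$ in $H^1(M_1)$. As above, a subsequence has a weak limit $f\ne0$. For $w\in H_0^1(M)$ we have $d_{g_k}w\to d_{g_0}w$ in $L^2$, so $f$ is $g_0$-solenoidal. Take $\chi$ as in the proof of Proposition~\ref{pr_3}. For smooth $h$, formula \eqref{P} shows that $P_{g_k}h\to P_{g_0}h$ uniformly. Hence
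\[
(P_{g_0}f,h)=\lim(f_k,P_{g_k}h)=\lim(P_{g_k}f_k,h)=0 .
\]
Thus $I_{g_0}f=0$, a contradiction. This proves (b).

Metrics that are close in $C^2(M)$ have extensions that are close in $C^2(M_1)$, so (b) gives the openness in Corollary~\ref{cor_1}. Real analytic metrics are dense, and for $m=2$ the simple ones are s-injective by \cite{SU-JAMS}. This gives the density.

\subsection{Proof of Proposition~\ref{pr_1}}\label{s_3}
Let $S^k$ be the class of symbols with $|\partial^\alpha p(\zeta)|\le C_\alpha\jb\zeta^{k-|\alpha|}$. We use the commutator estimate of Calder\'on and Coifman--Meyer \cite{Calderon,CM}: for $p\in S^1$, $q\in S^0$ and $h\in W^{1,\infty}$,
\be{Cal}
\|[p(D),h]\|_{L^2\to L^2}+\|[q(D),h\partial_j]\|_{L^2\to L^2}\le C\|h\|_{W^{1,\infty}},
\ee
where $C$ depends on finitely many seminorms of $p$ and $q$. The second bound follows from the first with $p(D)=q(D)\partial_j$.

Let $\zeta=(\xi,\eta)$ be dual to $(x,v)$, let $\hat u$ be the unitary Fourier transform, and put $\|u\|_{s,r}=\|\jb\xi^s\jb\eta^r\hat u\|$. Bounded Lipschitz functions are multipliers of $H^s$ for $|s|\le1$. Hence for every weight $a$ and every $r$,
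\be{E}
\|E_af\|_{s,r}\le C\|f\|_s,\qquad\|E_a^*u\|_s\le C\|u\|_{s,-r},\qquad|s|\le1 .
\ee
The generator of $U_t$ on $L^2$ is $X$, with domain $\mathcal D=\{u\in L^2:Xu\in L^2\}$. By Friedrichs' lemma, $C_0^\infty$ is dense in $\mathcal D$. The adjoint $X^*=-X-\operatorname{div}Y$ has the same domain.

\begin{lemma}\label{l_av}
Let $\psi$ be a smooth convex function on $\R^n$ with $\nabla\psi\in S^0$. Let $Q=q(D)$, where $q=\xi\cdot\nabla\psi(\eta)/\jb\zeta$. Then for $u\in\mathcal D$,
\be{mor}
\int\frac{\psi''(\eta)\xi\cdot\xi}{\jb\zeta}\,|\hat u|^2\,\d\zeta\le2|(Xu,Qu)|+C_\psi\|u\|^2 .
\ee
If $Xu=G-F$ with $F,G\in L^2$, then
\be{av}
\|u\|_{1/2,-2}^2\le C\big(\|u\|^2+\|u\|\,\|G\|+\|F\|_{-1/2,2}^2\big).
\ee
\end{lemma}

\begin{proof}
By density it suffices to prove \eqref{mor} for $u\in C_0^\infty$. We have
\[
2\Re(Xu,Qu)=([Q,X]u,u)+O(\|u\|^2).
\]
On the Fourier side $v\cdot\nabla_x$ is $-\xi\cdot\nabla_\eta$. So $[Q,v\cdot\nabla_x]$ is the multiplier with symbol
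\[
\xi\cdot\nabla_\eta q=\frac{\psi''(\eta)\xi\cdot\xi}{\jb\zeta}-\frac{(\xi\cdot\nabla\psi)(\xi\cdot\eta)}{\jb\zeta^3},
\]
whose last term is bounded. Next, $Q$ is the sum over $j$ of the products of $D_{x^j}\jb D^{-1}$ and $(\partial_j\psi)(D_v)$. The first factor has a bounded commutator with $Y$, by \eqref{Cal} in $\R^{2n}$. So does the second, by \eqref{Cal} in $v$ for fixed $x$, because $Y$ differentiates only in $v$. Hence $[Q,Y]$ is bounded, and \eqref{mor} follows.

For $\psi=\jb\eta$ we have $\psi''\ge\jb\eta^{-3}$ and $|q|\le1$. Since $\jb\zeta\le\jb\xi\jb\eta$, we get
\[
\|u\|_{1/2,-2}^2\le C\big(|(Xu,Qu)|+\|u\|^2\big)<\infty .
\]
Now \eqref{av} follows from $|(F,Qu)|\le\|F\|_{-1/2,2}\|u\|_{1/2,-2}$.
\end{proof}

Fix $\eps_0>0$ so small that $J_\eps=(1-\eps X)^{-1}$ has norm at most $2$ for $0<\eps\le\eps_0$. Then $\|XJ_\eps\|+\|XJ_\eps^*\|\le C/\eps$. By \eqref{av} with $F=0$, \eqref{E} and duality,
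\be{J}
\|E_a^*J_\eps\|_{L^2\to H^{1/2}}+\|J_\eps E_a\|_{H^{-1/2}\to L^2}\le C\eps^{-1/2}.
\ee
Let $S$ be bounded on $L^2$. By \eqref{J} with $\eps=\eps_0$, the map $E_a^*S:L^2\to H^{1/2}$ is bounded if $XS$ is, and $SE_a:H^{-1/2}\to L^2$ is bounded if $SX$ is. With the notation $[S]_\eps=\|(1-\eps X)S(1-\eps X)\|$, we also get
\be{S1}
\|E_{a'}^*SE_a\|_{H^{-1/2}\to H^{1/2}}\le C\eps^{-1}[S]_\eps .
\ee

To differentiate, we use the group $V_tu=(D\varphi_t)^T(u\circ\varphi_t)$ on $\mathbb C^{2n}$-valued functions. It satisfies $\nabla U_t=V_t\nabla$. Its generator is $X+\Phi$, where $\Phi=(DX)^T\in L^\infty$. Define $V[\sigma]$ in the same way as $U[\sigma]$. If $\sigma'$ is a finite measure, then
\be{parts}
\begin{gathered}
XU[\sigma]=U[\sigma]X=-U[\sigma'],\\
(X+\Phi)V[\sigma]=V[\sigma](X+\Phi)=-V[\sigma'] .
\end{gathered}
\ee
So for $S=U[\sigma]$ or $S=V[\sigma]$, both $XS$ and $SX$ are bounded. If $\sigma''$ is a finite measure, then also $[S]_{\eps_0}\le C$.

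This proves Proposition~\ref{pr_1} for $s=-1/2$. The case $s=1/2$ follows from the same bounds and the identities
\be{diff}
\begin{aligned}
\nabla U[\sigma]E_af&=V[\sigma]\Big(E_{\nabla a}f+\sum_{k=1}^ne_kE_a\partial_kf\Big),\\
\partial_jE_a^*U[\sigma]u&=E^*_{\partial_ja}U[\sigma]u+E_a^*\,e_j^TV[\sigma]\nabla u,
\end{aligned}
\ee
where $e_1,\dots,e_n\in\R^{2n}$ are the coordinate vectors in the $x$ directions. Interpolation gives the other values of $s$. \qed

\subsection{Negligible operators}\label{s_4}
We call a family of operators $K=K_g$ \textit{negligible} if for each $\eps>0$ there are a constant $C_\eps$ and a $C^{1,1}$ neighborhood of $g_0$ in which
\[
|(Kf,h)|\le\eps\big(\|f\|_{-1/2}^2+\|h\|_{-1/2}^2\big)+C_\eps\big(\|f\|_{-1}^2+\|h\|_{-1}^2\big).
\]

\begin{proposition}\label{pr_4}
Let $a,a'$ be weights, and let $\sigma$ be a compactly supported function such that $\sigma''$ is a finite measure. Then $E_{a'}^*(V[\sigma]-U[\sigma])E_a$ is negligible. If $\sigma(0)=0$, so is $E_{a'}^*U[\sigma]E_a$.
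\end{proposition}

The proof needs a substitute for Egorov's theorem. It is related to the invariance of H-measures under $C^1$ changes of variables \cite{Tartar}.

\begin{lemma}\label{l_cone}
Let $\alpha\in S^0(\R^{2n})$ be real, vanish for $|\zeta|\le1$, and be supported in a closed cone $\mathcal C$. Let $\vartheta_k$ be uniformly bi-Lipschitz maps of $\R^{2n}$ onto itself, and let $\vartheta$ be a $C^1$ diffeomorphism with $D\vartheta_k\to D\vartheta$ in $L^\infty_{\rm loc}$. Let $w$ be continuous and compactly supported, and suppose that
\[
D\vartheta(z)^T\mathcal C\cap\mathcal C=\{0\}\quad\text{for }z\in\supp w .
\]
If $A_k=\alpha(D/R_k)$ with $R_k\to\infty$, then $\|A_kw\vartheta_k^*A_k\|\to0$. Here $\vartheta_k^*u=u\circ\vartheta_k$.
\end{lemma}

\begin{proof}
The symbols of $A_k$ are bounded in $S^0$, and those of $R_kA_k$ are bounded in $S^1$. So by \eqref{Cal},
\be{Ah}
\|[A_k,h]\|\le CR_k^{-1}\|h\|_{W^{1,\infty}} .
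\ee
Next, let $\Psi_s=\mathrm{id}+sh$, $0\le s\le1$, where $h$ is vector valued and small in $W^{1,\infty}$. On $H^1$,
\[
\frac{\d}{\d s}\Psi_s^*A_k(\Psi_s^*)^{-1}=\Psi_s^*\big[(h\circ\Psi_s^{-1})\cdot\nabla,A_k\big](\Psi_s^*)^{-1}.
\]
Integrating and using \eqref{Cal}, we get
\be{Psi}
\|[\Psi_1^*,A_k]\|\le C\|h\|_{W^{1,\infty}} .
\ee

Fix a small $\delta>0$. Cover $\supp w$ by finitely many balls $B_i$ of radius at most $1$, centered at points $z_i\in\supp w$, on which $|w-w(z_i)|\le\delta$ and, for large $k$, $|D\vartheta_k-D\vartheta(z_i)|\le\delta$. Let $\ell(z)=\vartheta_k(z_i)+D\vartheta(z_i)(z-z_i)$. On $B_i$ we have $\vartheta_k=\ell\circ(\mathrm{id}+h)$ with $\|h\|_{W^{1,\infty}}\le C\delta$. Extend $h$ by composing it with the nearest point projection onto $\bar B_i$, and let $\vartheta_{ki}=\ell\circ(\mathrm{id}+h)$ on $\R^{2n}$. The condition on $\mathcal C$ gives $A_k\ell^*A_k=0$. So \eqref{Psi} yields $\|A_k\vartheta_{ki}^*A_k\|\le C\delta$.

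Choose real $\beta_i\in C_0^\infty(B_i)$ with $\sum\beta_i^2\le1$, and with equality on $\supp w$. Put $\beta_{ki}=\beta_i\circ\vartheta_k^{-1}$. Then $\beta_i\vartheta_k^*=\vartheta_{ki}^*\beta_{ki}$. For $\|u\|=\|u'\|=1$, Cauchy--Schwarz in $i$ and \eqref{Ah} give
\begin{align*}
(w\vartheta_k^*A_ku,A_ku')&=\sum_i(w\vartheta_{ki}^*\beta_{ki}A_ku,\beta_iA_ku')\\
&=\sum_iw(z_i)(A_k\vartheta_{ki}^*A_k\beta_{ki}u,\beta_iu')+O(\delta)+O_\delta(R_k^{-1}).
\end{align*}
Since $\sum_i\|\beta_{ki}u\|\|\beta_iu'\|\le1$, the last sum is $O(\delta)$. The constants in the $O(\delta)$ terms do not depend on the cover. Let $k\to\infty$ and then $\delta\to0$.
\end{proof}

From now on, $\phi\in C_0^\infty(-3,3)$ is a fixed real function equal to $1$ on $[-2,2]$.

\begin{proof}[Proof of Proposition~\ref{pr_4}]
\textit{Short times.} Let $\sigma_\eps(t)=\phi(t/\eps)\sigma(t)$ and $\mu_\eps=(1+\eps\partial_t)^2\sigma_\eps$. The measures $\sigma_\eps$, $\eps\sigma_\eps'$ and $\mu_\eps$ have total variation $O(\eps)$. If $\sigma(0)=0$ this improves to $O(\eps^2)$, since $\sigma$ is Lipschitz. By \eqref{parts},
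\begin{align*}
(1-\eps X)U[\sigma_\eps](1-\eps X)&=U[\mu_\eps],\\
(1-\eps X)V[\sigma_\eps](1-\eps X)&=V[\mu_\eps]+O(\eps^2).
\end{align*}
Also $\|V_t-U_t\|\le C|t|$ for small $t$. By \eqref{S1}, the contribution of $\sigma_\eps$ to either operator in the proposition has norm $O(\eps)$ from $H^{-1/2}$ to $H^{1/2}$. It therefore suffices to show that $E_{a'}^*S_0E_a$ is negligible when $S_0$ is $U[\sigma]$ or $V[\sigma]$ and $0\notin\supp\sigma$.

\textit{Times away from zero.} Choose $\beta\in C_0^\infty(B\times\{|v|<2R_0\})$ equal to $1$ on the supports of $a$ and $a'$. Let $\varphi_t^0=(x_t,v_t)$ be the flow for $g_0$, which is $C^1$. Suppose that $t\in\supp\sigma$ and that $z$ and $\varphi^0_t(z)$ lie in $\supp\beta$. The trajectory between them is a geodesic in $B$, possibly constant. There are no conjugate points and $t\neq0$, so $\partial x_t/\partial v$ is invertible. Thus $D\varphi_t^0(z)^T(\xi,0)$ has a nonzero $\eta$ component for each $\xi\ne0$. By compactness, there is $c>0$ such that the cone $\mathcal C=\{|\eta|\le2c|\xi|\}$ satisfies $D\varphi_t^0(z)^T\mathcal C\cap\mathcal C=\{0\}$ for all such $(t,z)$.

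Take $\alpha$ as in Lemma~\ref{l_cone}, equal to $1$ where $|\eta|\le c|\xi|$ and $|\zeta|\ge2$. For $R\ge1$ put $A=\alpha(D/R)$ and $S=A\beta S_0\beta A$. The commutators $[X,A]$ and $[X,\beta]$ are bounded uniformly in $R$, so $[S]_{\eps_0}\le C$. We claim that
\be{S0}
\|S\|\to0\quad\text{as }(R,g)\to(\infty,g_0).
\ee
As $g\to g_0$ in $C^{1,1}$, the flows converge uniformly, and $DX$ converges in $L^\infty$ to a uniformly continuous matrix. Gronwall's inequality for the variational equation then gives $D\varphi_t\to D\varphi_t^0$ in $L^\infty$. Therefore $\beta U_t\beta$ and $\beta V_t\beta$ have the form $w_gU_t$, where $w_g$ converges in $L^\infty$ to a continuous function supported in $\supp\beta\cap\varphi^0_{-t}(\supp\beta)$. Lemma~\ref{l_cone} applies for each $t\in\supp\sigma$, along any sequence $(R_k,g_k)\to(\infty,g_0)$. Dominated convergence in $t$ proves \eqref{S0}.

Write $J=J_{\eps_0}$ and $S=J\tilde SJ$, where $\|\tilde S\|\le C$. Then
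\[
S=J_\eps SJ_\eps+(1-J_\eps)J\tilde SJ+JJ_\eps\tilde SJ(1-J_\eps).
\]
Here $(1-J_\eps)J=J(1-J_\eps)=-\eps J_\eps XJ$, and the bounded operator $XJ$ commutes with $J_\eps$. So \eqref{J} gives
\[
\|E_{a'}^*SE_a\|_{H^{-1/2}\to H^{1/2}}\le C\big(\eps^{-1}\|S\|+\eps^{1/2}\big).
\]
By \eqref{S0}, this can be made as small as we wish by fixing first $\eps$, and then $R$ and a neighborhood of $g_0$.

Finally,
\[
E_{a'}^*(S_0-S)E_a=E_{a'}^*\beta S_0\beta(1-A)E_a+E_{a'}^*(1-A)\beta S_0\beta AE_a .
\]
On the support of the symbol of $1-A$ we have $\jb\xi\le C_R\jb\eta$. By \eqref{E}, $(1-A)E_a$ and $(1-A)E_{a'}$ are thus bounded from $H^{-1}$ to $L^2$. The operators $X\beta S_0\beta$ and $\beta S_0\beta AX$ are bounded. Hence the form of the last display is at most
\[
C_R\big(\|f\|_{-1}\|h\|_{-1/2}+\|f\|_{-1/2}\|h\|_{-1}\big),
\]
and Young's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr_2}}\label{s_5}
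We first prove a converse to the averaging estimate. Fix a nonzero real radial function $\kappa_0\in C_0^\infty(\{1<|v|<2\})$.

\begin{lemma}\label{l_rev}
Let $f\in L^2(\R^n)$, $F=\kappa_0(v)f(x,v)$, and $Xu=G-F$ with $u,G\in L^2$. Then
\[
\|f\|_{-1/2}^2\le C\big(\|u\|^2+\|G\|^2+\|\delta_ef\|_{-3/2}^2+\|f\|_{-1}^2\big).
\]
\end{lemma}

\begin{proof}
Put $\mathcal E=\|u\|^2+\|G\|^2$. We have $\|F\|_{-1/2,r}\le C_r\|f\|_{-1/2}$ for all $r$. So by \eqref{av}, $\|u\|_{1/2,-2}^2\le C(\mathcal E+\|f\|_{-1/2}^2)$.

Let $\psi_1$ be a smooth radial convex function that vanishes for $|\eta|\le1$, has positive definite Hessian for $2\le|\eta|\le4$, and equals $|\eta|-\mathrm{const}$ for $|\eta|\ge5$. Apply \eqref{mor} with $\psi=R\psi_1(\eta/R)$, $R\ge1$. Now $|q|\le1$ and $q=0$ for $|\eta|\le R$, so
\[
|(F,Qu)|\le R^{-4}\|F\|_{-1/2,6}\|u\|_{1/2,-2}.
\]
For $2R\le|\eta|\le4R$, the factor in front of $|\hat u|^2$ in \eqref{mor} is at least $cR^{-2}|\xi|^2/\jb\xi$. Hence
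\be{shell}
\int_{2R\le|\eta|\le4R}\frac{|\xi|^2}{\jb\xi}|\hat u|^2\,\d\zeta\le CR^{-2}\|f\|_{-1/2}^2+C_R\mathcal E .
\ee

The equation for $u$ reads $\xi\cdot\nabla_\eta\hat u=\hat F-\hat H$, where $H=G-Yu$ satisfies $\|H\|_{0,-1}^2\le C\mathcal E$. Write $\eta=\eta'+s\xi/|\xi|$ with $\eta'\perp\xi$. For almost all $(\xi,\eta')$, integration by parts in $s$ gives
\be{flux}
\int\phi(s/R)\hat F\,\d s=-\frac{|\xi|}R\int\phi'(s/R)\hat u\,\d s+\int\phi(s/R)\hat H\,\d s .
\ee
We use this for $|\eta'|\le R$. The first integral on the right then involves only $2R\le|\eta|\le4R$, and the second only $|\eta|\le4R$. Moreover,
\[
\Big|\int\big(1-1_{|\eta'|\le R}\,\phi(s/R)\big)\hat F\,\d s\Big|^2\le CR^{-2}\int\jb\eta^4|\hat F|^2\,\d s ,
\]
because the integrand on the left vanishes for $|\eta|\le R$. Together with \eqref{flux}, Cauchy--Schwarz and \eqref{shell}, this gives
\be{slice}
\int\jb\xi^{-1}\int_{\xi^\perp}\Big|\int\hat F\,\d s\Big|^2\d\eta'\,\d\xi\le CR^{-2}\|f\|_{-1/2}^2+C_R\mathcal E ,
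\ee
with $C$ independent of $R$.

By the Fourier slice theorem, the integral over $\xi^\perp$ is a positive multiple of $\int_{\xi^\perp}\kappa_0(v)^2|\hat f(\xi,v)|^2\,\d v$, where $\hat f$ is the transform in $x$. A symmetric tensor is zero if it vanishes on $\xi^\perp$ and its contraction with $\xi$ vanishes. So for $|\xi|\ge1$,
\[
|\hat f(\xi)|^2\le C\int_{\xi^\perp}\kappa_0(v)^2|\hat f(\xi,v)|^2\,\d v+C|\xi|^{-2}|\widehat{\delta_ef}(\xi)|^2 .
\]
Multiply by $\jb\xi^{-1}$, integrate, and use \eqref{slice} with $R$ large. The region $|\xi|\le1$ contributes at most $C\|f\|_{-1}^2$.
\end{proof}

\textit{The inequality in $H^{-1/2}$.} By \eqref{S1}, $P$ and $L$ are bounded from $H^{-1/2}$ to $H^{1/2}$. So it suffices to prove \eqref{G1} for $f\in L^2$. Let $\sigma_0=1_{t>0}\,\phi(t/t_0)$, with $t_0$ so small that trajectories starting in $\supp b$ stay over $B$ for $|t|\le6t_0$. Then $\sigma_0'$ is the Dirac mass at $0$ plus a smooth function $\sigma_1$. By \eqref{parts}, the functions $u_i=U[\sigma_i]E_bf$ satisfy
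\[
Xu_0=-E_bf-u_1 .
\]
The geodesic flow preserves $\det g\,\d x\,\d v$. Thus, with $\check\sigma(t)=\sigma(-t)$,
\[
\int|u_i|^2\det g\,\d x\,\d v=\big(E_{b'}^*U[\sigma_i*\check\sigma_i]E_bf,f\big).
\]
The function $\sigma_i*\check\sigma_i-\|\sigma_i\|_{L^2}^2\rho$ vanishes at $0$, and its second derivative is a finite measure. By Proposition~\ref{pr_4}, for each $\eps>0$ and for $g$ close enough to $g_0$,
\[
\|u_0\|^2+\|u_1\|^2\le C(Pf,f)+\eps\|f\|_{-1/2}^2+C_\eps\|f\|_{-1}^2 .
\]
Apply Lemma~\ref{l_rev} to the field $\chi f$, with $u=\kappa_0u_0/\kappa_*$ and $G=(u_0Y\kappa_0-\kappa_0u_1)/\kappa_*$. Since $\|\delta_e(\chi f)\|_{-3/2}\le C(\|\delta_ef\|_{-3/2}+\|f\|_{-1})$, we get
\[
\|\chi f\|_{-1/2}^2\le C\big((Pf,f)+\|\delta_ef\|_{-3/2}^2+\eps\|f\|_{-1/2}^2\big)+C_\eps\|f\|_{-1}^2 .
\]
Add $\|(1-\chi)f\|_{-1/2}^2$ to both sides and fix $\eps$ small. By \eqref{L}, this gives \eqref{G1}.

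\textit{The inequality in $H^{1/2}$.} By \eqref{diff}, for Schwartz $f$,
\[
\partial_jLf=L\partial_jf+\sum_{k=1}^nE_{b'}^*e_j^T\big(V[\rho]-U[\rho]\big)e_kE_b\,\partial_kf+L_jf .
\]
Here $L_j$ collects the terms in which a derivative falls on $b$, $b'$ or $1-\chi$. By \eqref{S1}, all operators on the right are bounded from $H^{-1/2}$ to $H^{1/2}$. Hence $L$ and $P$ map $H^{1/2}$ to $H^{3/2}$, and interpolation gives the stated mapping properties. The operators in the sum are negligible by Proposition~\ref{pr_4}. Pair the identity with $\partial_jf$ and apply \eqref{G1} to $f$ and to each $\partial_jf$. With a smaller $c$ and a larger $C$, we obtain
\be{G2}
\Re(Lf,\Lambda^2f)\ge c\|f\|_{1/2}^2-C\|f\|_0^2,\qquad f\in H^{1/2}.
\ee

\textit{Regularity.} We use the classical representation of a fractional power by resolvents. Put $T=L-c\Lambda^{-1}+C\Lambda^{-2}$, with constants valid in both \eqref{G1} and \eqref{G2}. For $f\in H^{-1/2}$ and $t>0$, let $h=(\Lambda^2+t)^{-1}f\in H^{3/2}$. The two inequalities give
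\be{res}
\Re\big(Tf,\Lambda^2(\Lambda^2+t)^{-1}f\big)=(T\Lambda^2h,\Lambda^2h)+t\Re(Th,\Lambda^2h)\ge0 .
\ee
Define bounded positive Fourier multipliers $\Pi_\tau$ by
\[
\Pi_\tau^2=\frac1\pi\int_0^\tau\frac{\Lambda^2}{\Lambda^2+t}\frac{\d t}{\sqrt t}\quad(s=0),\qquad
\Pi_\tau^2=\frac{\tau\Lambda^2}{\Lambda^2+\tau}\quad(s=1/2).
\]
In both cases the symbol of $\Pi_\tau$ increases to $\jb\xi^{s+1/2}$ as $\tau\to\infty$. By \eqref{res}, $\Re(Tf,\Pi_\tau^2f)\ge0$. Therefore
\[
c\|\Pi_\tau f\|_{-1/2}^2\le\|Lf\|_{s+1}\|\Pi_\tau f\|_{-1/2}+C\|f\|_{s-1/2}^2 .
\]
So $\|\Pi_\tau f\|_{-1/2}$ is bounded by the right side of \eqref{reg}, and monotone convergence finishes the proof. \qed

\subsection{Proof of Theorem~\ref{thm_2}}
From now on $g=g_0\in C^2$, and $X$ is the geodesic vector field on the unit sphere bundle. Proposition~\ref{pr_2} gains half a derivative, and this is enough for the Pestov identity. For Lipschitz fields, that identity was used at low regularity in \cite{IK1}.

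\begin{lemma}\label{l_pestov}
Let $f\in H^{1/2}$ have compact support in $B$, and let $If=0$. If $m=0$, then $f=0$. If $m=1$, then $f=-du$ for some $u\in H^1$ with compact support in $B$.
\end{lemma}

\begin{proof}
We may take $f$ real. Let $u(x,\omega)$ be the integral of $f$ over the forward geodesic in $B$ from $(x,\omega)$. With $\chi=1$ on $\supp f$, we have
\[
U[1_{t>0}\rho]E_bf(x,r\omega)=\kappa(r)r^{m-1}u(x,\omega).
\]
So $u\in H^1(SB)$ by Proposition~\ref{pr_1}, and $Xu=-f$. For $x$ near $\partial B$, either the forward or the backward geodesic misses $\supp f$. Since $If=0$, it follows that $u$ has compact support.

For a smooth metric and a smooth compactly supported $u$, the Pestov identity \cite[Proposition~2.2]{PSU-Beurling} states that
\be{Pestov}
\|\nabla^vXu\|^2-(n-1)\|Xu\|^2=\|X\nabla^vu\|^2-(\mathcal R\nabla^vu,\nabla^vu)
\ee
in $L^2(SB)$. Here $\nabla^v$ is the vertical gradient, and $\mathcal R$ is the curvature operator in the Jacobi equation. Identify $SB$ with $B\times S^{n-1}$ through the frame $g^{-1/2}$. All terms of \eqref{Pestov} are then continuous in $g\in C^2$, so the identity holds for $C^2$ metrics.

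It extends to compactly supported $u\in H^1$ with $\nabla^vXu\in L^2$. Indeed, in a product chart $(x,\theta)$ the coefficients of $X$ are $C^1$, so this condition means $X\partial_\theta u\in L^2$. Localize $u$ by a partition of unity and mollify. By Friedrichs' lemma, the resulting $u_\eps$ satisfy $u_\eps\to u$ in $H^1$ and $X\partial_\theta u_\eps\to X\partial_\theta u$ in $L^2$. Hence every term converges.

For our $u$, the field $\nabla^vu$ is a normal field of class $H^1_0$ along almost every geodesic. By Santal\'o's formula, the right side of \eqref{Pestov} is the integral of its index form over all geodesics. Since there are no conjugate points, it is positive unless $\nabla^vu=0$. If $m=0$, the left side is $-(n-1)\|f\|^2$, so $f=0$. If $m=1$, the left side is zero. Then $u$ depends only on $x$, and $f=-du$.
\end{proof}

\textit{The case $m\le1$.} Let $f\in L^2(M)$ with $If=0$, and let $\tilde f=f-dw$ be as in \eqref{gauge}. Since $\delta_e\tilde f\in L^2$, formula \eqref{Lf} gives $L\tilde f\in H^2$. So $\tilde f\in H^{1/2}$ by Proposition~\ref{pr_2}, and Lemma~\ref{l_pestov} applies. If $m=0$, then $f=\tilde f=0$. If $m=1$, then $f=d(w-u)$. The function $w-u$ is constant in $B\setminus M$ and vanishes near $\partial B$, so it belongs to $H^1_0(M)$.

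For surfaces we need a $C^2$ version of the surjectivity theorem of Pestov and Uhlmann \cite{PU}.

\begin{lemma}\label{l_onto}
Let $m=0$. For each $F\in H^{3/2}(M_1)$ there is $h\in H^{1/2}$, with compact support in $B$, such that $Nh=F$ in $M_1$.
\end{lemma}

\begin{proof}
Take $\chi=1$ on $M_1$. We claim that $(Lf,f)\ge c\|f\|_{-1/2}^2$ for some $c>0$. Otherwise there are $f_k$ with $\|f_k\|_{-1/2}=1$ and $(Lf_k,f_k)\to0$. Then $(1-\chi)f_k\to0$ in $H^{-1/2}$, and $Lf_k\to0$ in $H^{1/2}$ because $L\ge0$. Since the $\chi f_k$ have a common compact support, a subsequence of $f_k$ converges to some $f$, weakly in $H^{-1/2}$ and strongly in $H^{-1}$. By \eqref{G1}, $f\ne0$. Also $f=\chi f$ and $Pf=Lf=0$. Two applications of Proposition~\ref{pr_2} give $f\in H^{1/2}$. Then $If=0$, which contradicts Lemma~\ref{l_pestov}.

So $L:H^{-1/2}\to H^{1/2}$ is invertible. Extend $F$ to a compactly supported element of $H^{3/2}$ and solve $Lh_0=\sqrt{\det g}\,F$. Again $h_0\in H^{1/2}$ by Proposition~\ref{pr_2}, and we take $h=\chi h_0$.
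\end{proof}

\textit{The case $n=2$.} We adapt two ideas from the smooth theory: holomorphic integrating factors \cite{SaloU,PSU-surfaces}, and products of fiberwise holomorphic first integrals \cite{PSU-Anosov}. Our first integrals are only in $H^1$, and Trudinger's inequality is what allows us to exponentiate them.

By the Schauder theory of the Beltrami equation \cite[Chapter~15]{AIM}, there is an isothermal coordinate $z:B\to\mathbb C$ which is a diffeomorphism onto its image, of class $C^{2,\alpha}$ for all $\alpha<1$. Write $g=e^{2\lambda}|\d z|^2$. Then $\lambda\in C^{1,\alpha}$, so both $z$ and $\lambda$ lie in $H^{3/2}(M_1)$. Let $\theta$ be the argument of $\d z(\omega)$. The coordinates $(z,\theta)$ on $SM_1$ are $C^1$, and $X=\eta_++\eta_-$, where
\[
\eta_+=e^{-\lambda+i\theta}\big(\partial_z+i(\partial_z\lambda)\partial_\theta\big),\qquad\eta_-=\overline{\eta_+} .
\]
The operator $\eta_\pm$ shifts Fourier modes in $\theta$ by $\pm1$. Direct computation gives
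\be{eta}
\begin{gathered}
Xz=\eta_+z,\qquad X(i\theta-\lambda)=-2\eta_+\lambda,\\
\eta_-(e^{-k\lambda}qe^{ik\theta})=e^{-(k+1)\lambda}(\partial_{\bar z}q)e^{i(k-1)\theta}
\end{gathered}
\ee
for functions $q$ independent of $\theta$.

Let $F$ be $z$ or $\lambda$, and take $h$ from Lemma~\ref{l_onto}. The function $(x,\omega)\mapsto2\pi Ih(\gamma_{x,\omega})$ lies in $H^1(SM_1)$, by \eqref{Uf} and Proposition~\ref{pr_1}. It is flow invariant and even in $\omega$, and its mean over the fiber is $F$. Let $w_F\in H^1$ be the sum of its positive Fourier modes. Comparing modes in the invariance equation gives $Xw_F=-\eta_+F$. So by \eqref{eta},
\[
Z=z+w_z,\qquad W=\exp(i\theta-\lambda-2w_\lambda)
\]
are constant along almost every geodesic.

Both belong to $L^p(SM)$ for all $p<\infty$. To see this, take $C^1$ flow box coordinates $(y,t)\in\R^2\times\R$. For almost every $t_0$ we have $w_F(\cdot,t_0)\in H^1$. By Trudinger's inequality \cite{Trudinger}, $\exp|w_F(\cdot,t_0)|$ is locally in every $L^p$. Since $\partial_tw_F=-\eta_+F$ is bounded, the same holds for $\exp|w_F|$.

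For almost every $x$, the function $w_F(x,\cdot)$ lies in the Banach algebra $H^1(S^1)$. Hence for $j\ge0$,
\be{modes}
Z^jW^m=z^je^{-m\lambda}e^{im\theta}+\text{higher modes}.
\ee

We now argue by induction on $m$, the cases $m=0,1$ being known. Symmetric $m$-tensors correspond to the sums $f=\sum f_ke^{ik\theta}$ over $|k|\le m$, $k\equiv m\pmod2$. This correspondence preserves $L^2$ and $H^1_0$, and turns $d$ into $X$. Let $m\ge2$, and let $f\in L^2(M)$ be real with $If=0$. Santal\'o's formula and \eqref{modes} give
\[
0=\int_{SM}fZ^jW^m=2\pi\int_{z(M)}z^jf_{-m}e^{(2-m)\lambda}\,\d A,\qquad j\ge0,
\]
where $\d A$ is Lebesgue measure on $\mathbb C$. Let $q\in H^1_{\rm loc}(\mathbb C)$ be the Cauchy transform of $f_{-m}e^{(2-m)\lambda}$, so that $\partial_{\bar z}q=f_{-m}e^{(2-m)\lambda}$. It is holomorphic in the connected set $\mathbb C\setminus z(M)$, and the moment conditions make it vanish near infinity. So it vanishes outside $z(M)$, and
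\[
p=e^{(m-1)\lambda}qe^{-i(m-1)\theta}
\]
is an $(m-1)$-tensor in $H^1_0(M)$. By \eqref{eta}, $\eta_-p=f_{-m}e^{-im\theta}$. Therefore $f-X(p+\bar p)$ has only modes with $|k|\le m-2$, and its ray transform vanishes. By induction it equals $Xp'$, where $p'\in H_0^1$ is an $(m-3)$-tensor, or $p'=0$ if $m=2$. The function $p+\bar p+p'$ corresponds to an $(m-1)$-tensor in $H^1_0(M)$, so $f$ is potential. This proves Theorem~\ref{thm_2}. \qed

\begin{remark}
For $m=0$ and simple $g\in C^2$, the transform is injective even on $L^1(M)\cap H^{-3/2}(\R^n)$. Indeed, $P$ is bounded on $L^1$ and, by duality, from $H^{-3/2}$ to $H^{-1/2}$. Mollification shows that the two extensions agree. Let $If=0$ and $F\in C^\infty$. With $h_0$ as in the proof of Lemma~\ref{l_onto}, we get $(f,\sqrt{\det g}\,F)=(f,Ph_0)=(Pf,h_0)=0$. This covers $L^p(M)$ whenever $p>1$ and $p\ge2n/(n+3)$. For $n\le3$, that is the full range of exponents in \cite{KMS}.
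\end{remark}

\end{document}
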